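\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}

\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\HH{\mathbb H^3}
\newcommand\kk{\mathbf k}
\newcommand\cL{\mathcal L}
\newcommand\cP{\mathcal P}
\newcommand\cQ{\mathcal Q}
\newcommand\cW{\mathcal W}
\newcommand\Ga{\Gamma}
\newcommand\De{\Delta}
\newcommand\La{\Lambda}
\newcommand\Si{\Sigma}
\newcommand\eps{\varepsilon}
\newcommand\tors{\operatorname{tors}}
\newcommand\vol{\operatorname{vol}}
\newcommand\Nov[2]{\widehat{\Q #1}{}^{#2}}

\begin{document}

\title{On torsion gradients of cusped hyperbolic $3$-manifolds}
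\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It has been conjectured that in every cofinal tower of regular covers of a finite-volume hyperbolic $3$-manifold the torsion in first homology grows exponentially, at a rate given by the volume. We bound torsion through the vanishing of twisted cohomology over arbitrary fields. We then prove that (i) the conjecture fails for every orientable cusped manifold, and in particular for every hyperbolic knot complement, since each has a cofinal regular tower with subexponential torsion growth, and (ii) given finitely many closed geodesics in a closed hyperbolic $3$-manifold, some finite cover fibers with all their elevations homotopic into the fiber.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

By L\"uck's approximation theorem, $l^2$-Betti numbers measure the growth of rational homology in towers of finite covers. Much effort has gone into finding a similar meaning for $l^2$-torsion. The book \cite{Lu02} and the survey \cite{Lu16} describe the background.

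The central case is that of an orientable hyperbolic $3$-manifold $M$ of finite volume. Put $G=\pi_1M$. A \emph{residual chain} is a sequence $G_1\supset G_2\supset\ldots$ of finite-index normal subgroups of $G$ with trivial intersection, or equivalently a cofinal tower of regular covers. For a finitely generated group $\Theta$ let
$$\tau(\Theta):=\log|\tors H_1(\Theta;\Z)|.$$
The $l^2$-torsion of $M$ is $-\vol(M)/6\pi$ by \cite{LS99}. The \emph{torsion growth conjecture} predicts that for every residual chain the \emph{torsion gradient} satisfies
\begin{equation}\label{eq-conj}
\lim_{i\to\infty}\frac{\tau(G_i)}{[G:G_i]}=\frac{\vol(M)}{6\pi}.
\end{equation}
Versions of it are due to Bergeron and Venkatesh \cite{BV13}, L\"uck \cite{Lu13} and L\^e \cite{Le18}. For arbitrary cofinal towers it is Problem 3.6 of the list \cite{K3}.

L\^e \cite{Le18} proved that the upper limit in \eqref{eq-conj} is at most $\vol(M)/6\pi$. In the negative direction, Brock and Dunfield \cite{BD15} found homology spheres which Benjamini--Schramm converge to $\HH$, but these are not covers of one manifold. Kammeyer \cite{Ka26} recently disproved the related determinant approximation conjecture, using the Heisenberg group. Closest to the present article is the work of Guo \cite{Gu26}. He showed that the checkerboard manifold of an ideal right-angled polyhedron has a cofinal tower of link complements in $S^3$, and these have no torsion. Such a tower cannot be regular: in a cofinal regular tower all slopes eventually become longer than $2\pi$, and then no Dehn filling is $S^3$.

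We show that \eqref{eq-conj} fails for regular towers, and that it does so for all cusped manifolds.

The idea of working over all fields at once is suggested by the method of Grabowski and Schick \cite{GS17} for computing homology gradients over an arbitrary field, which we recall on an example in Section~\ref{sec-mot}. Our tool for bounding torsion is Theorem~\ref{thm-tool}. Section~\ref{sec-def} collects the results quoted from the literature. The following three theorems are proved in Section~\ref{sec-app}.

\begin{theorem}\label{thm-main}
Let $M$ be an orientable non-compact hyperbolic $3$-manifold of finite volume. Then $G=\pi_1M$ has a residual chain such that
$$\lim_{i\to\infty}\frac{\tau(G_i)}{[G:G_i]}=0.$$
The chain can be chosen inside any given finite-index subgroup of $G$.
\end{theorem}

\begin{remarks}
\begin{enumerate}[(i),wide]
\item The theorem applies to the complement of every hyperbolic knot or link. Nothing is assumed about arithmeticity, symmetries or geodesic surfaces.
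\item It says nothing about closed manifolds or about congruence towers, which are the subject of \cite{BV13}. It is compatible with \cite[Conjecture 1]{Le18}, which asks only that the rate $\vol(M)/6\pi$ be attained by some sequence of covers.
\end{enumerate}
\end{remarks}

Theorem~\ref{thm-main} follows by Dehn filling from a statement about closed orbifolds. Let $\Ga$ be a cocompact lattice in $\mathrm{PSL}_2(\C)$, and let $\cL$ be a non-empty union of finitely many $\Ga$-orbits of axes of loxodromic elements. For a torsion-free subgroup $\De\subset\Ga$ of finite index, let $\De_\ell$ be the stabilizer of $\ell\in\cL$ in $\De$, and put
$$\overline\De:=\De/\langle \De_\ell\colon \ell\in\cL\rangle .$$

\begin{theorem}\label{thm-closed}
For every $\eps>0$, every finite-index subgroup of $\Ga$ contains a torsion-free subgroup $\De$, normal and of finite index in $\Ga$, such that $\tau(\overline\De)\le\eps\,[\Ga:\De]$.
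\end{theorem}

On the way we strengthen Agol's virtual fibering theorem \cite{Ag08,Ag13}.

\begin{theorem}\label{thm-fiber}
There is a torsion-free subgroup $\La\subset\Ga$ of finite index and a fibration of $\La\backslash\HH$ over the circle whose fiber subgroup contains $\La_\ell$ for every $\ell\in\cL$.
\end{theorem}

\begin{remarks}
\begin{enumerate}[(i),wide]
\item Several ingredients are borrowed. The use of valuations in Theorem~\ref{thm-tool} follows Bieri and Groves \cite{BG84}. The passage from a taut surface to a fibration is Agol's argument \cite{Ag08} in the algebraic form of Kielak \cite{Ki20}. The walls of Subsection~\ref{sub-closed} are modelled on those of Wise \cite{Wi04}, and the height-raising map used there is the criterion of Bieri and Renz \cite{BR88}.
\item The main new step is Lemma~\ref{lem-tunnel}. Through the Cannon--Thurston map, it shows that the relations imposed along $\cL$ can replace all the relations which cross a wall.
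\end{enumerate}
\end{remarks}

\section{Motivation -- the lamplighter group}\label{sec-mot}

In \cite{GS17}, Pontryagin duality for an abelian group of lamps turns an element of a group ring into a family of operators on finite graphs. The kernels of these operators are then computed over every field. The same computation also controls torsion, as the next example shows.

Let $L_n$ be the wreath product of $\Z/2$ with the cyclic group $\langle t\rangle$ of order $n$. Let $u$ be the lamp at the origin and put $p=(1+u)/2$. Consider multiplication by
$$S=1-3t\qquad\text{and}\qquad T=1-3tp$$
on $\Z[\frac12][L_n]$. The characters $x\in\{0,1\}^n$ of the lamp group split this module into $2^n$ summands of rank $n$. On each summand both operators have the form $1-3A$, where $A$ is the adjacency operator of a directed graph.

For $S$ the graph is always an $n$-cycle. The determinant is $1-3^n$, and the normalized logarithm of the order of the cokernel tends to $\log 3$. For $T$ the edge from $i$ to $i+1$ is present only if $x_i=1$. With a single exception the graph is a union of paths, so the matrix is unitriangular and invertible over every field. The normalized logarithm now tends to $0$.

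Thus torsion disappears once homology vanishes over all fields, for all characters outside a negligible set, and a triangular structure gives such vanishing. Below there will be one cohomology class, loosely analogous to a lamp, for each wall in a finite cover of a $3$-manifold. The negligible set will have codimension two, and the triangular structure will come from a valuation.

\section{Definitions and preliminaries}\label{sec-def}

We fix $\Ga$ and $\cL$ as in the introduction. In this section $\La$ is a torsion-free subgroup of finite index in $\Ga$, and $Y=\La\backslash\HH$. Each $\La_\ell$ is infinite cyclic. The generators of these groups define finitely many closed geodesics in $Y$, which we call \emph{cores}.

A class in $H^1(Y;\Q)$ is \emph{horizontal} if it vanishes on every core, and \emph{transverse} if it vanishes on no core. Both properties pass to finite covers, and so does being fibered. We use the same symbol for a class and its pullbacks.

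\subsection{Surfaces and fibrations}

For a group $\Theta$ and a homomorphism $\eta\colon\Theta\to\R$, the Novikov ring $\Nov\Theta\eta$ consists of the formal sums whose support has finitely many elements in each set $\{\eta\le s\}$.

\begin{proposition}\label{prop-thurston}
\begin{enumerate}[(i),wide]
\item The Thurston norm on $H^1(Y;\R)$ is a norm whose unit ball is a rational polytope. The fibered classes are the rational points in the open cones over certain top-dimensional faces \cite{Th86}.
\item A non-zero integral class is dual to a norm-minimizing embedded surface whose components are incompressible and non-separating. If the class is not fibered, then the components of this surface and of its complement have quasi-convex fundamental groups \cite{Th79,Bo86}.
\item If $\psi\neq0$ is rational and $H_*(Y;\Nov\La\psi)=0$, then $\psi$ is fibered.
\item Let $N$ be a component of $Y$ cut along a surface as in (ii). Let $R_-$ be the part of $\partial N$ where the coorientation points out of $N$. Then all $l^2$-Betti numbers of $(N,R_-)$ vanish \cite{He23}.
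\end{enumerate}
\end{proposition}

In (iii), Poincar\'e duality gives the same vanishing for $-\psi$. So $\ker\psi$ is finitely generated by Sikorav's theorem (see \cite{Ki20}), and Stallings' theorem \cite{St62} applies.

\begin{proposition}[{\cite[Theorem 5.2]{Ki20}}]\label{prop-kielak}
Let $\Theta$ be a finitely generated RFRS group, and let $D_*$ be a finite complex of finitely generated free $\Q\Theta$-modules whose $l^2$-Betti numbers vanish. Then there are a finite-index subgroup $\Theta'$ and $\eta\in H^1(\Theta';\Z)$ such that $\Nov{\Theta'}\eta\otimes_{\Q\Theta'}D_*$ is acyclic.
\end{proposition}

Suppose that $\psi$ is fibered, and let $F=\ker\psi$. The fibration lifts to a function $h\colon\HH\to\R$ with $h(gx)=h(x)+\psi(g)$, which we call the \emph{height}. Each level $S_s=h^{-1}(s)$ is a plane, and the circle $\partial F$ compactifies it to a disc.

\begin{proposition}[\cite{CT07}]\label{prop-ct}
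The inclusion $S_s\to\HH$ extends to a continuous map $S_s\cup\partial F\to\HH\cup S^2$. The boundary map $\kappa\colon\partial F\to S^2$ is surjective and independent of $s$. Its fibers are the classes of the equivalence relation generated by identifying the two ends of each leaf of the stable and the unstable lamination of the monodromy.
\end{proposition}

\subsection{Separability and Dehn filling}

By \cite{Ag13}, the group $\La$ is virtually compact special. Let $K_q$ be the subgroup generated by the $q$-th powers of all elements of all the groups $\La_\ell$.

\begin{proposition}\label{prop-special}
\begin{enumerate}[(i),wide]
\item Quasi-convex subgroups of a virtually compact special hyperbolic group are separable and are virtual retracts \cite{HW08}. The product of two such subgroups is separable \cite{Mi06}.
\item Let $W_1,\ldots,W_k$ be quasi-convex subgroups of $\La$ which meet every $\La_\ell$ trivially. There is $q_0$ with the following property. For every positive multiple $q$ of $q_0$, the group $\La/K_q$ is infinite, hyperbolic and virtually compact special \cite{Wi21,AGM16}, and each $W_i$ maps injectively onto a quasi-convex subgroup of it \cite[Section 4]{AGM09}. In particular $\La/K_q$ is virtually RFRS \cite{Ag08}.
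\end{enumerate}
\end{proposition}

\begin{lemma}\label{lem-classes}
\begin{enumerate}[(i),wide]
\item Some finite cover of $Y$ has a transverse class and a non-zero horizontal class.
\item Let $w$ be transverse and let $v\neq0$ be horizontal. Then $w+\Q v$ consists of transverse classes and contains a class which is not fibered. If $v$ is fibered, then it contains two such classes.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Cyclic subgroups are virtual retracts. So in a suitable regular cover every core is non-zero in rational homology, and a generic class is transverse. An infinite RFRS group surjects onto $\Z$, so a finite-index subgroup of $\La/K_q$ provides a non-zero horizontal class. Now take a common cover.

(ii) The first statement is clear, and in particular the line misses $0$. The Thurston norm is linear on each fibered cone and tends to infinity at both ends of the line. Hence the line is not contained in one cone. So either $w$ is not fibered, or the line meets the boundary of a fibered cone in a rational point. If $v$ is fibered, then the two ends of the line lie in opposite fibered cones. The closures of these cones meet only in $0$, so the line leaves them at distinct points.
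\end{proof}

\subsection{Torsion in abelian covers}

Let $H$ be a non-trivial finitely generated free abelian group. A finitely generated $\Z[H]$-module is \emph{pseudo-zero} if its localization at $(f)$ vanishes for every prime element $f\in\Z[H]$. Such a module has Alexander polynomial $1$. The following is therefore a special case of \cite[Theorem 4]{Le14}.

\begin{proposition}\label{prop-le}
Let $C_*$ be a complex of finitely generated free $\Z[H]$-modules such that $H_1(C_*)$ is pseudo-zero. Then
$$\lim_{n\to\infty}\frac{\log|\tors H_1(C_*\otimes_{\Z[H]}\Z[H/nH])|}{|H/nH|}=0 .$$
\end{proposition}

\section{Computational tool}\label{sec-tool}

A \emph{valued field} is a field $\kk$ of any characteristic together with a valuation $\nu\colon\kk\to\R\cup\{\infty\}$. For a character $\chi\colon\Theta\to\kk^*$, we write $\kk_\chi$ for $\kk$ with $\Theta$ acting through $\chi$. Note that $\nu\circ\chi\in H^1(\Theta;\R)$.

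\begin{theorem}\label{thm-tool}
Let $\Theta$ be a finitely presented group and let $w_1,\ldots,w_k\in H^1(\Theta;\Z)$ have sum $\psi\neq0$. Suppose that
$$H^0(\Theta;\kk_\chi)=H^1(\Theta;\kk_\chi)=0$$
for every valued field $(\kk,\nu)$ and every character $\chi$ such that $\nu\circ\chi\in\psi+\R w_j$ for some $j$. Let $H=H_1(\Theta;\Z)/\tors$, and let $\Theta(n)$ be the kernel of $\Theta\to H/nH$. Then
$$\lim_{n\to\infty}\frac{\tau(\Theta(n))}{[\Theta:\Theta(n)]}=0.$$
\end{theorem}

\begin{proof}
Let $C_*$ be the chain complex of the $H$-cover of a finite presentation complex of $\Theta$. By Proposition~\ref{prop-le} it suffices to show that $H_1(C_*)$ is pseudo-zero. Fix a prime element $f\in\Z[H]$. Let $\kk$ be the fraction field of $\Z[H]/(f)$, and let $\chi\colon\Theta\to H\to\kk^*$ be the tautological character. We construct a valuation as in the hypothesis.

Suppose first that some $w_j$ is not constant on the support of $f$. Let $H'\subset H$ be the kernel of $w_j$. No non-zero multiple of $f$ lies in $\Z[H']$. So $\Z[H']$ embeds in $\kk$, and $\kk$ is a finite extension of its fraction field. The formula
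$$\nu\Big(\sum a_g\,g\Big)=\min\{\psi(g)\colon a_g\neq0\}$$
defines a valuation on $\Z[H']$, and we extend it to $\kk$. Then $\nu\circ\chi-\psi$ vanishes on $H'$, so it is a real multiple of $w_j$.

Otherwise every $w_j$ is constant on the support of $f$, and hence so is $\psi$. This includes the case where $f$ is a prime number. The domain $\Z[H]/(f)$ is then graded by $\psi$. Taking the lowest degree of an element gives a valuation with $\nu\circ\chi=\psi$.

In both cases the hypothesis applies. The complex $\operatorname{Hom}_{\Z[H]}(C_*,\kk)$ is dual to $C_*\otimes\kk$, so the latter has no homology in degrees $0$ and $1$. Now localize at $(f)$. By Nakayama's lemma $C_1\to C_0$ becomes a split surjection. Hence $H_1(C_*)_{(f)}\otimes\kk=H_1(C_*\otimes\kk)=0$, and Nakayama's lemma gives $H_1(C_*)_{(f)}=0$.
\end{proof}

\section{Applications}\label{sec-app}

We prove the three theorems in reverse order. Two geometric lemmas are stated here and proved in Section~\ref{sec-geom}.

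\subsection{Proof of Theorem~\ref{thm-fiber}}

We have to find a horizontal fibered class on a finite cover. The first step is to find a horizontal class whose dual surface cuts every core.

\begin{lemma}\label{lem-cut}
There are a torsion-free subgroup $\La\subset\Ga$ of finite index, a non-zero horizontal integral class $w$ on $Y=\La\backslash\HH$, and a dual surface $\Si$ as in Proposition~\ref{prop-thurston}(ii), such that no positive power of a core is freely homotopic into $Y\smallsetminus\Si$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem-classes}, some cover $Y$ has a transverse integral class $\alpha$ which is not fibered. Let $A$ be a dual surface as in Proposition~\ref{prop-thurston}(ii), and let $A_0$ be one of its components. As $A_0$ is not a fiber, $\pi_1A_0$ is a proper subgroup of $\pi_1(Y\smallsetminus A_0)$. By separability it remains proper in some finite quotient of $\pi_1Y$. In the corresponding cover, the graph dual to the preimage of $A_0$ has at least twice as many edges as vertices, so its first Betti number is at least $2$. We replace $Y$ by this cover and $A$ by its preimage.

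The classes dual to the components of $A$ now span a space of dimension at least $2$. This space contains $\alpha$, and its elements vanish on every component of $A$. So it contains a primitive integral class $\phi$ such that
\begin{equation}\label{eq-phi}
0<|\alpha(c)|<|\phi(c)|\quad\text{for every core $c$ of $Y$.}
\end{equation}

Let $\widehat Y$ be the infinite cyclic cover defined by $\phi$, with deck generator $t$. Lift each component of $A$ once, to get a compact surface $\widehat A\subset\widehat Y$. Let $m$ be a large prime and $Y_m=\widehat Y/\langle t^m\rangle$. Let $w\in H^1(Y_m;\Z)$ be dual to the image of the cycle $\widehat A-t\widehat A$. Each core of $Y$ has a single elevation to $Y_m$, and this elevation is $t$-invariant. Hence $w$ is horizontal.

Let $\Si\subset Y_m$ be dual to $w$ as in Proposition~\ref{prop-thurston}(ii), with $\Si=\emptyset$ if $w=0$. Homotope it to a pleated surface $\Si'$. The Thurston norm of $w$ is at most $2|\chi(A)|$, and the injectivity radius of $Y_m$ is at least that of $Y$. So the number and the diameters of the components of $\Si'$ are bounded independently of $m$.

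Since $\phi$ is primitive, it is dual to a connected surface in $Y$, and this surface has $m$ disjoint lifts to $Y_m$. For large $m$ one lift $B$ misses $\Si'$, and also misses the image of a fixed compact connected set containing $\widehat A\cup t\widehat A$. Because $B$ is connected, the map $H_2(Y_m\smallsetminus B)\to H_2(Y_m)$ is injective. Moreover $Y_m\smallsetminus B$ lifts to a subset of $\widehat Y$ containing $\widehat A\cup t\widehat A$. It follows that $\Si$ has a compact lift $\widehat\Si$ which is homologous in $\widehat Y$ to $\widehat A-t\widehat A$.

Let $c$ be a core of $Y$. Its preimage in $\widehat Y$ consists of $|\phi(c)|$ proper lines, which $t$ permutes cyclically. Their intersection numbers with $\widehat A$ have sum $\alpha(c)$, so by \eqref{eq-phi} they are not all equal. Hence one of the lines has non-zero intersection number with $\widehat A-t\widehat A$, and so with $\widehat\Si$. If a power of the elevation of $c$ to $Y_m$ were homotopic off $\Si$, then this line would be properly homotopic off $\widehat\Si$, which is impossible. In particular $w\neq0$, and $Y_m$ is the required cover.
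\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-fiber}]
Take $Y$, $w$ and $\Si$ from Lemma~\ref{lem-cut}. We may assume that $w$ is not fibered. Let $N$ range over the components of $Y$ cut along $\Si$. The groups $\pi_1N$ are quasi-convex and meet every $\La_\ell$ trivially. By Proposition~\ref{prop-special} they embed in a virtually RFRS group $\Theta=\La/K_q$. By Proposition~\ref{prop-thurston}(iv), the complex
$$D_*=\bigoplus_N\Q\Theta\otimes_{\Q\pi_1N}C_*(\widetilde N,\widetilde R_-)$$
has vanishing $l^2$-Betti numbers. We restrict to an RFRS subgroup of finite index and apply Proposition~\ref{prop-kielak}. This gives a finite-index subgroup $\Theta'\subset\Theta$ and a class $\eta$. Let $Y'\to Y$ be the corresponding cover and $\La'=\pi_1Y'$. The class $\eta$ is horizontal on $Y'$, because cores have finite order in $\Theta$.

Over $\Q\Theta'$, the complex $D_*$ is the sum of the complexes induced from the pairs $(N',R'_-)$, where $N'$ ranges over the components of $Y'$ cut along the preimage of $\Si$. Each summand has a chain contraction with entries in $\Nov{\Theta'}\eta$. Discarding the terms outside $\pi_1N'$ is a map of $\Q\pi_1N'$-bimodules. So $C_*(\widetilde N',\widetilde R'_-)$ has a chain contraction with entries in $\Nov{\pi_1N'}\eta$. Let $\gamma$ be the direct sum of these contractions.

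Triangulate $Y'$ so that the preimage of $\Si$ is a subcomplex. The simplices of $Y'$ correspond to the simplices of the pieces $N'$ which are not in $R'_-$. In $\HH$, give each lift of a piece an integer \emph{level}, which increases by $1$ on crossing a lift of $\Si$ positively. Every simplex in $\HH$ inherits a level, and $g\in\La'$ shifts levels by $w(g)$. The differential of $C_*(\HH)$ is $\partial=\partial_0+\partial_1$. Here $\partial_0$ is the sum of the differentials of the pairs, and $\partial_1$ raises the level by $1$. The map $\gamma$ preserves levels.

Choose also a real function $e$ on simplices with $e(g\sigma)=e(\sigma)+\eta(g)$. Each of $\gamma$ and $\partial_1$ lowers $e$ by at most some constant $c$. Fix a rational $\eps$ with $0<2c\eps<1$ such that $\psi=w+\eps\eta$ is non-zero. Since $\psi=\eps\eta$ on each $\pi_1N'$, the entries of $\gamma$ lie in $\Nov{\La'}\psi$. We have
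$$\partial\gamma+\gamma\partial=1+(\partial_1\gamma+\gamma\partial_1),$$
and the term in brackets raises the function $\mathrm{level}+\eps e$ by at least $1-2c\eps>0$. So this null-homotopic chain map is invertible over $\Nov{\La'}\psi$, and therefore $H_*(Y';\Nov{\La'}\psi)=0$. By Proposition~\ref{prop-thurston}(iii), the horizontal class $\psi$ is fibered.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-closed}}\label{sub-closed}

By Theorem~\ref{thm-fiber} and Lemma~\ref{lem-classes}(i), the given finite-index subgroup contains a torsion-free subgroup $\La$, normal and of finite index in $\Ga$, such that $Y=\La\backslash\HH$ has a horizontal fibered class and a transverse class. By Lemma~\ref{lem-classes}(ii), after scaling, there are transverse integral classes $\alpha$ and $\beta$, neither of them fibered, such that
$$\psi=\alpha+\beta$$
is horizontal and fibered. Choose surfaces dual to $\alpha$ and to $\beta$ as in Proposition~\ref{prop-thurston}(ii), transverse to each other. Let $\cP$ be the set of the components of their preimages in $\HH$, taken separately for the two surfaces. We call its elements \emph{planes}.

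Each plane $\Pi$ is cooriented, and its stabilizer in $\La$ is a quasi-Fuchsian group acting cocompactly on it. So $\Pi$ is at finite Hausdorff distance from the convex hull of its limit circle. It bounds two closed \emph{half-spaces}, and each half-space $U$ meets $S^2$, away from the limit circle, in an open disc $\Omega_U$. We will use two further properties.

\begin{enumerate}[(a)]
\item The stabilizer of $\Pi$ meets every $\La_\ell$ trivially, since $\alpha$ and $\beta$ are transverse. Hence no endpoint of a line $\ell\in\cL$ lies on the limit circle of $\Pi$.
\item The class $\psi$ is non-zero on the stabilizer of $\Pi$. Otherwise this closed surface group would have finite index in $\ker\psi$, which is not quasi-convex.
\end{enumerate}

By (a), an oriented line $\ell\in\cL$ has an intersection number $\Pi\cdot\ell\in\{0,\pm1\}$ with $\Pi$. It is zero exactly when both endpoints of $\ell$ lie in the same disc. If $\De\subset\La$ has finite index and $\cQ\subset\cP$ is $\De$-invariant, let $w_\cQ\in H^1(\De;\Z)$ be the class dual to the image of $\cQ$. Thus $w_\cP=\psi$.

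The first deferred lemma splits $\psi$ into horizontal classes with sparse support.

\begin{lemma}\label{lem-walls}
For every $R>0$ there are a subgroup $\De\subset\La$, normal and of finite index in $\Ga$, and a partition of $\cP$ into finitely many $\De$-invariant sets $\cQ$ with the following properties.
\begin{enumerate}[(1)]
\item Distinct planes of $\cQ$ are at distance greater than $R$.
\item Suppose that $\Pi\in\cQ$ and $\ell\in\cL$ satisfy $d(\Pi,\ell)\le R$ and $\Pi\cdot\ell=0$. Then every plane of $\cQ$ within distance $R$ of $\ell$ is a $\De_\ell$-translate of $\Pi$.
\item The class $w_\cQ$ is horizontal.
\end{enumerate}
\end{lemma}

Let $h$ be the height function of $\psi$. Let $\Phi^s$ be the lift to $\HH$ of a smooth flow on $Y$ transverse to the fibers, normalized so that $h\circ\Phi^s=h+s$. Since $\psi$ is horizontal, $h$ is bounded on each $\ell\in\cL$. Let $\ell_s$ be the curve $z\mapsto\Phi^{s-h(z)}(z)$, $z\in\ell$. It lies in the level $S_s$, is invariant under $\La_\ell$, and stays at bounded distance from $\ell$.

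Let $U$ be a half-space. A \emph{tunnel} of height $s$ in $U$ consists of a line $\ell\in\cL$ with both endpoints in $\Omega_U$, and two points $p^-$, $p^+$ of $\ell_s$, in this order, such that the rays $(-\infty,p^-]$ and $[p^+,\infty)$ of $\ell_s$ lie in the interior of $U$. An \emph{$s$-route} in $U$ is a finite concatenation of paths in $U\cap\{h\ge s\}$ and of jumps, in either direction, between the points $p^\pm$ of tunnels of height $s$.

A point $y\in U$ is \emph{free} if it is the origin of a ray in $U\cap S_{h(y)}$ which converges to a point of $\kappa^{-1}(\Omega_U)\subset\partial F$. The second deferred lemma is as follows.

\begin{lemma}\label{lem-tunnel}
There is $r_0>0$ such that, for every half-space $U$, all points of $U$ at distance at least $r_0$ from $\partial U$ are free. Any two free points of $U$ of height at least $s$ are joined by an $s$-route in $U$.
\end{lemma}

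We now verify the hypothesis of Theorem~\ref{thm-tool}.

\begin{proposition}\label{prop-vanish}
Let $\De$ and $\cQ$ be as in Lemma~\ref{lem-walls}, with $R$ sufficiently large. Let $(\kk,\nu)$ be a valued field, and let $\chi\colon\overline\De\to\kk^*$ satisfy $\nu\circ\chi\in\psi+\R w_\cQ$. Then $H^0(\overline\De;\kk_\chi)=H^1(\overline\De;\kk_\chi)=0$.
\end{proposition}

\begin{proof}
\emph{Step 1: the choice of $R$.} Fix a $\La$-invariant triangulation of $\HH$ in which all planes are subcomplexes. Let $D$ bound the diameter of every simplex and the oscillation of $h$ on it. Put $T=2D+1$. For an edge $e=xy$ let
$$s(e)=\max(h(x),h(y))+D+1.$$
Then $\Phi^T(e)\subset\{h\ge s(e)\}$. Choose $r_1$ so large that whenever a point $z$ is at distance at least $r_1-D$ from a plane, the segment $\Phi^{[0,T]}(z)$ is at distance at least $r_0$ from that plane.

For each half-space $U$ and each vertex $x\in U$, choose a free point $\theta_U(x)\in U$ of height at least $h(x)+T$. If $d(x,\partial U)\ge r_1$, we take $\theta_U(x)=\Phi^T(x)$. For the other vertices a choice exists, because by (b) there are free points of arbitrarily large height. We make the choices $\La$-equivariantly in $(U,x)$.

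Consider the pairs $(U,e)$ where $e=xy$ is an edge in $U$ with a vertex at distance less than $r_1$ from $\partial U$. For each such pair, Lemma~\ref{lem-tunnel} provides an $s(e)$-route from $\theta_U(x)$ to $\theta_U(y)$, and we choose these routes equivariantly. There are finitely many $\La$-orbits of pairs. So there is $r\ge r_1+D$ such that:
\begin{itemize}
\item all paths in the route for $(U,e)$, including the points $p^\pm$, lie within distance $r$ of $\partial U$;
\item for each of its tunnels, $d(\ell,\partial U)\le r$ and $\ell_{s(e)}$ lies within distance $r$ of $\ell$;
\item for each of its tunnels, the points of $\ell$ corresponding to $p^-$ and $p^+$ are at distance at most $r$.
\end{itemize}
Let $R\ge4r$. None of the choices so far depends on $\De$.

\emph{Step 2: closing the tunnels.} The planes of $\cQ$ are disjoint. Let $N$ be the closure of a component of their complement, and let $\De_N$ be its stabilizer in $\De$, which acts cocompactly on $N$. Let $\Pi$ be a boundary plane of $N$, and let $U\supset N$ be the half-space bounded by $\Pi$. By Lemma~\ref{lem-walls}(1), all points of $U$ within distance $r$ of $\Pi$ lie in $N$. In particular the paths of the routes chosen for $U$ lie in $N$.

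Let $(\ell,p^-,p^+)$ be a tunnel of height $s$ in one of these routes. Let $\delta$ be the generator of $\De_\ell$ which translates forwards. We claim that $\delta\in\De_N$, and that $p^+$ is joined to $\delta p^-$ by a path in $N\cap S_s$.

By (a) we have $\delta\Pi\neq\Pi$, so $d(\Pi,\delta\Pi)>4r$. Hence the translation length of $\delta$ exceeds $2r$, and $\delta p^-$ comes after $p^+$ on $\ell_s$. Let $J$ be the segment of $\ell_s$ between them. By Lemma~\ref{lem-walls}(2), the only planes of $\cQ$ which could meet $J$ are the $\delta^i\Pi$. But $J\subset\delta^i[p^+,\infty)$ for $i\le0$, and $J\subset\delta^i(-\infty,p^-]$ for $i\ge1$. So $J$ lies in the interior of every $\delta^iU$, and hence in the interior of $N$. The interior of $N$ thus contains both $p^-$ and $\delta p^-$, and the claim follows.

\emph{Step 3: raising the height.} A $1$-cocycle $u\colon\overline\De\to\kk_\chi$ defines an affine action $gz=\chi(g)z+u(g)$ of $\De$ on $\kk$. Every $\De_\ell$ acts trivially. The class $w_\cQ$ vanishes on $\De_N$, so $\nu\circ\chi=\psi$ on $\De_N$.

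For a $\De_N$-equivariant map $f$ from the vertices of $N$ to $\kk$, put
$$m(f)=\min\big\{\nu(f(x)-f(y))-h(x)\colon xy\text{ is an oriented edge of }N\big\}.$$
The expression in braces is $\De_N$-invariant, so $m(f)>-\infty$. Extend $f$ to all points of $N$ by sending each point, equivariantly, to a vertex of the smallest simplex containing it. Suppose that $z$ and $z'$ are joined by a path in $N\cap\{h\ge s\}$. Then the corresponding vertices are joined by an edge path in $N\cap\{h\ge s-D\}$, and the ultrametric inequality gives
\begin{equation}\label{eq-ultra}
\nu(f(z)-f(z'))\ge m(f)+s-D.
\end{equation}
By Step 2 the same inequality holds for the points $p^\pm$ of a tunnel of height $s$ in one of our routes, because $f(\delta p^-)=\delta f(p^-)=f(p^-)$.

Define an equivariant map $\theta$ from the vertices of $N$ to $N$ as follows. If $x$ is at distance less than $r_1$ from a boundary plane, then this plane is unique, and we put $\theta(x)=\theta_U(x)$ for the corresponding $U\supset N$. Otherwise we put $\theta(x)=\Phi^T(x)$.

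Let $e=xy$ be an edge of $N$. If both vertices are of the second kind, then $\Phi^T(e)$ is a path from $\theta(x)$ to $\theta(y)$ in $N\cap\{h\ge s(e)\}$. If not, then these two points are joined by the route chosen for $(U,e)$. In both cases \eqref{eq-ultra} gives
$$\nu(f(\theta x)-f(\theta y))\ge m(f)+s(e)-D\ge m(f)+h(x)+1.$$
Therefore $m(f\circ\theta)\ge m(f)+1$.

\emph{Step 4: a fixed point.} Equivariant maps exist, since $\De_N$ acts freely on vertices. By Step 3 there is a sequence $f_n$ of them with $m(f_n)\to\infty$. Fix a vertex $o\in N$ and put $z_n=f_n(o)$. Joining $o$ to $go$ by an edge path shows that $\nu(gz_n-z_n)\to\infty$ for every $g\in\De_N$.

By (b), every boundary plane of $N$ is stabilized by some $g_0\in\De_N$ with $\psi(g_0)\neq0$. Then $\chi(g_0)\neq1$, which already shows that $H^0=0$. Moreover $g_0$ has a unique fixed point $z\in\kk$, and
$$g_0z_n-z_n=(\chi(g_0)-1)(z_n-z).$$
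So $z_n\to z$, and hence $z$ is fixed by all of $\De_N$.

Thus every $\De_N$ has a unique fixed point. For two regions adjacent along a plane, both fixed points equal that of the element $g_0$ of this plane. So all the fixed points coincide, and their common value is fixed by $\De$. This means that $u$ is a coboundary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-closed}]
Take $\De$ as in Proposition~\ref{prop-vanish}. The group $\Theta=\overline\De$ is finitely presented. By Lemma~\ref{lem-walls}(3) the classes $w_\cQ$ descend to $\Theta$, and their sum is $\psi$. So Theorem~\ref{thm-tool} applies.

Let $\De(n)\subset\De$ be the preimage of $\Theta(n)$. It is normal in $\Ga$, because $\Ga$ acts on $\Theta$ by automorphisms and $\Theta(n)$ is characteristic. It contains every $\De_\ell$, so $\overline{\De(n)}=\Theta(n)$. Hence $\tau(\overline{\De(n)})/[\Ga:\De(n)]\to0$, and $\De(n)$ is the required subgroup for large $n$.
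\end{proof}

\subsection{Proof of Theorem~\ref{thm-main}}

Let $G'\subset G$ be a normal subgroup of finite index and let $\eps>0$. We will find a subgroup $G''\subset G'$, normal and of finite index in $G$, with $\tau(G'')\le\eps[G:G'']$. Since $G$ is residually finite, the theorem then follows by induction.

Let $P_1,\ldots,P_k$ represent the cusp subgroups of $G$, and choose a primitive element $\lambda_i$ in each $P_i$. Let $n$ be a large multiple of $[G:G']$. By Thurston's Dehn surgery theorem \cite{Th79}, the group
$$\Ga=G/\langle\!\langle\lambda_1^n,\ldots,\lambda_k^n\rangle\!\rangle$$
is a cocompact lattice in $\mathrm{PSL}_2(\C)$, and the image of $P_i$ is the stabilizer of a loxodromic axis $\ell_i$. Let $\cL$ be the union of the orbits of the $\ell_i$. It is non-empty because $M$ has a cusp.

Apply Theorem~\ref{thm-closed} to the image of $G'$, and let $G''\subset G$ be the preimage of the resulting group $\De$. The kernel of $G\to\Ga$ lies in $G'$, so $G''\subset G'$. This kernel is generated by parabolic elements of $G''$, and the cusp subgroups of $G''$ map onto the groups $\De_\ell$. Hence $\overline\De$ is the quotient of $G''$ by the subgroup generated by all its cusp subgroups.

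Let $X$ be a compact core of the cover of $M$ corresponding to $G''$. The sequence of the pair $(X,\partial X)$ gives an exact sequence
$$0\to H_1(\overline\De;\Z)\to H_1(X,\partial X;\Z)\to\widetilde H_0(\partial X;\Z)\to0,$$
whose last term is free. By Poincar\'e--Lefschetz duality and universal coefficients,
$$\tors H_1(\overline\De;\Z)\cong\tors H_1(X,\partial X;\Z)\cong\tors H^2(X;\Z)\cong\tors H_1(X;\Z).$$
So $\tau(G'')=\tau(\overline\De)\le\eps[\Ga:\De]=\eps[G:G'']$. \qed

\section{Hyperbolic geometry computations}\label{sec-geom}

We keep the notation of Subsection~\ref{sub-closed}.

\subsection{Proof of Lemma~\ref{lem-walls}}

By cocompactness and (a), for each $\rho$ there is a bound on the length along which a line of $\cL$ stays within distance $\rho$ of a plane, or of a different line of $\cL$.

\emph{Step 1: walls.} Orient the lines of $\cL$ in a $\La$-invariant way. Whenever $\Pi\cdot\ell\neq0$, choose a \emph{crossing point} in $\Pi\cap\ell$, equivariantly. For fixed $\ell$, the group $\La_\ell$ acts freely, with finitely many orbits, on the planes with $\Pi\cdot\ell\neq0$. There are as many orbits of sign $+1$ as of sign $-1$, because $\psi$ is horizontal.

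Given $L$, we can therefore choose a $\La_\ell$-invariant perfect matching between the positive and the negative planes, such that the crossing points of matched planes bound an \emph{arc} of $\ell$ of length at least $L$. To do so, pair the orbits and shift by a high power of a generator of $\La_\ell$. Extend the matchings $\La$-equivariantly to all of $\cL$. They form the edges of a graph with vertex set $\cP$. A \emph{wall} is a connected component of this graph.

Consider an edge path without backtracking in a wall, with vertices $\Pi_0,\ldots,\Pi_n$ and $n\ge1$. Let its arcs lie on the lines $\ell_1,\ldots,\ell_n$. Then $\ell_i\neq\ell_{i+1}$, since a plane has only one partner along a given line. For $x\in\Pi_0$ and $y\in\Pi_n$, form a broken geodesic from $x$ to $y$ which alternates between the arcs and geodesic segments with both ends on one $\Pi_i$.

The planes are uniformly quasi-convex. So an arc has bounded overlap with each adjacent segment, and two consecutive arcs have bounded overlap with each other. By the local-to-global property of quasi-geodesics, there is a constant $E$ such that for all large $L$ the broken geodesic is within Hausdorff distance $E$ of the geodesic $[x,y]$. We may assume that $R\ge E$. If $L$ is large in terms of $R$, then every wall $\cW$ and its stabilizer $W\subset\La$ have the following properties.

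\begin{enumerate}[(i),wide]
\item \emph{The wall is a tree, and its planes are more than $R$ apart.} Indeed $d(x,y)\ge L-2E$.
\item \emph{If $\ell\in\cL$ is within distance $R$ of two planes of $\cW$, then they are matched along $\ell$.} Take $x$ and $y$ within distance $R$ of $\ell$. Then all the arcs lie within distance $R+E$ of $\ell$. So $\ell_i=\ell$ for all $i$, and hence $n=1$.
\item \emph{The group $W$ is quasi-convex.} It acts cocompactly on the union of the planes and arcs of $\cW$, and this union is quasi-convex.
\item \emph{The group $W$ meets every $\La_\ell$ trivially.} Let $1\neq g\in W\cap\La_\ell$. By (a), no non-trivial power of $g$ fixes a vertex of the tree $\cW$, so $g$ has an axis in it. The corresponding bi-infinite broken geodesic is within distance $E$ of $\ell$. So infinitely many planes of $\cW$ are within distance $R$ of $\ell$, contrary to (ii).
\end{enumerate}

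\emph{Step 2: the subgroup.} For $\De\subset\La$ normal and of finite index in $\Ga$, we partition $\cP$ into the sets $\cQ=\De\cW$, where $\cW$ is a wall. There are finitely many such sets, and $\La$ permutes them. Each is closed under all the matchings. For the positive generator $\delta$ of $\De_\ell$, the value $w_\cQ(\delta)$ is the sum of the numbers $\Pi\cdot\ell$ over the $\De_\ell$-orbits in $\cQ$. These numbers cancel in matched pairs, which proves (3).

For (1), there are finitely many $\La$-orbits of pairs $\Pi\neq\Pi'$ at distance at most $R$, so it suffices to treat one representative of each. Let $\cW$ be the wall of $\Pi$. By (i), the wall of $\Pi'$ is different. If it is not a $\La$-translate of $\cW$, there is nothing to arrange. If it is $g\cW$, then $g\notin W$, and we need $g\notin W\De$.

For (2), there are finitely many $\La$-orbits of pairs $(\Pi,\ell)$ to consider. Fix a representative, let $\cW$ be the wall of $\Pi$, and put $C=\La_\ell$. By (ii), $\Pi$ is the only plane of $\cW$ within distance $R$ of $\ell$. Let $\Pi,\Pi_1,\ldots,\Pi_k$ represent the $C$-orbits of planes within distance $R$ of $\ell$. If the wall of $\Pi_i$ is a translate $g_i\cW$, then $g_i\notin CW$, and we need $g_i\notin CW\De$. This condition ensures that no $C$-translate of $\Pi_i$ lies in $\De\cW$. Finally, for $g\in C$ we have $g\Pi\in\De\cW$ if and only if $g\in W\De$. So we also need
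\begin{equation}\label{eq-int}
C\cap W\De\subset\De .
\end{equation}

By (iii) and Proposition~\ref{prop-special}(i), all the conditions other than \eqref{eq-int} hold whenever $\De$ lies in a suitable finite-index normal subgroup $\De_0$ of $\La$. By (iii) and (iv), Proposition~\ref{prop-special}(ii) applies to the finitely many groups $W$ which occur. Choose $q$ as there, divisible by $[\La:\De_0]$, so that $K_q\subset\De_0$.

In $\La/K_q$ the image of $W$ is torsion-free and separable, while the image of $C$ is finite. So there is a finite quotient of $\La/K_q$ in which no non-trivial element of the image of $C$ falls into the image of $W$, for each of our finitely many pairs $(C,W)$. Let $\De$ be the intersection of all $\Ga$-conjugates of $\De_0$ and of the kernel of this finite quotient. Since $\La$ is normal in $\Ga$, so is $K_q$, and hence $K_q\subset\De$. Every element of $C\cap W\De$ lies in $K_q$, which gives \eqref{eq-int}. \qed

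\subsection{Proof of Lemma~\ref{lem-tunnel}}

Let $\Pi=\partial U$ and $I=\kappa^{-1}(\Omega_U)$. The set $I$ is open in $\partial F$. For $\ell\in\cL$, the curve $\ell_s$ converges at its two ends to the fixed points of $\La_\ell$ in $\partial F$. We call these the \emph{feet} of $\ell$. The map $\kappa$ sends the feet of $\ell$ to its endpoints.

\emph{Step 1: distant points are free.} By cocompactness, every point $y$ is within a uniformly bounded distance of some $\ell\in\cL$. Then $|h-h(y)|$ is uniformly bounded on $\ell$. So $\ell_{h(y)}$ is uniformly close to $\ell$, and $y$ is joined to it by a path of bounded diameter in $S_{h(y)}$.

The distance to the convex hull of the limit circle of $\Pi$ is a convex function on $\ell$. It is therefore non-decreasing along one of the two rays of $\ell$ starting at the point nearest to $y$. If $y\in U$ is far enough from $\Pi$, then the connecting path and the corresponding ray of $\ell_{h(y)}$ miss $\Pi$, and so lie in $U$. By (a), the ray ends in $\Omega_U$. Hence $y$ is free.

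\emph{Step 2: leaves are limits of lines.} We claim that the pair of ends of any leaf of the stable or the unstable lamination is a limit of pairs of feet of lines in $\cL$.

Let $f$ be the monodromy, and let $c$ be a closed geodesic in the fiber which represents a core. Since $\cL$ is $\La$-invariant, the ends of each lift of each curve $f^j(c)$ are the feet of a line in $\cL$. Let $\lambda$ be one of the two measured laminations. Let $j$ tend to $+\infty$ or to $-\infty$, whichever makes the intersection number $i(f^j(c),\lambda)$ tend to $0$. The lengths of the curves $f^j(c)$ tend to infinity, and their self-intersection numbers are constant.

After dividing by the length, a subsequence converges to a non-zero geodesic current $\mu$ with $i(\mu,\mu)=i(\mu,\lambda)=0$. So $\mu$ is a measured lamination \cite{Bo86}. Since $\lambda$ is minimal and filling, $\mu$ has the same support as $\lambda$. Every leaf in the support of $\mu$ is a limit of lifts of the curves $f^j(c)$, and the claim follows.

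\emph{Step 3: connectivity.} Fix $s$. Call two points of $U\cap\{h\ge s\}$ equivalent if they are joined by an $s$-route. Let $\xi\in I$. By Proposition~\ref{prop-ct}, a small half-disc neighbourhood of $\xi$ in $S_s\cup\partial F$ meets $S_s$ in a path-connected subset of the interior of $U$. So $\xi$ determines an equivalence class $[\xi]$, and the function $\xi\mapsto[\xi]$ is locally constant on $I$.

If both feet $\zeta$, $\zeta'$ of a line $\ell\in\cL$ lie in $I$, then two points far out on the two ends of $\ell_s$ form a tunnel. Hence $[\zeta]=[\zeta']$. By Step 2 and local constancy, $[\xi]=[\xi']$ whenever $\xi,\xi'\in I$ are the ends of a leaf. By Proposition~\ref{prop-ct}, the function $[\,\cdot\,]$ is therefore constant on the fibers of $\kappa$ in $I$.

The map $\kappa$ is a continuous surjection between compact Hausdorff spaces, so $I\to\Omega_U$ is a quotient map. Thus $[\,\cdot\,]$ descends to a locally constant function on the disc $\Omega_U$. Since the disc is connected, this function is constant.

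Finally, let $y$ be a free point with $h(y)\ge s$, and let its ray converge to $\xi\in I$. Follow the ray far out, and then follow the flow down to the level $S_s$. This flow segment has bounded length and starts close to the point $\kappa(\xi)\in\Omega_U$, so it stays in $U$. It ends close to $\xi$ in $S_s\cup\partial F$, because the flow induces the identity on $\partial F$. Hence $y\in[\xi]$, and all free points of height at least $s$ are equivalent. \qed

\begin{thebibliography}{AGM16}

\bibitem[Ag08]{Ag08} I.~Agol, \emph{Criteria for virtual fibering}, J. Topol. 1 (2008).

\bibitem[Ag13]{Ag13} I.~Agol, \emph{The virtual Haken conjecture}, with an appendix by I.~Agol, D.~Groves and J.~Manning, Doc. Math. 18 (2013).

\bibitem[AGM09]{AGM09} I.~Agol, D.~Groves, J.~Manning, \emph{Residual finiteness, QCERF and fillings of hyperbolic groups}, Geom. Topol. 13 (2009).

\bibitem[AGM16]{AGM16} I.~Agol, D.~Groves, J.~Manning, \emph{An alternate proof of Wise's malnormal special quotient theorem}, Forum Math. Pi 4 (2016).

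\bibitem[BKR]{K3} R.~\.I.~Baykur, R.~Kirby, D.~Ruberman (eds.), \emph{K3: a new problem list in low-dimensional topology}.

\bibitem[BV13]{BV13} N.~Bergeron, A.~Venkatesh, \emph{The asymptotic growth of torsion homology for arithmetic groups}, J. Inst. Math. Jussieu 12 (2013).

\bibitem[BG84]{BG84} R.~Bieri, J.~Groves, \emph{The geometry of the set of characters induced by valuations}, J. Reine Angew. Math. 347 (1984).

\bibitem[BR88]{BR88} R.~Bieri, B.~Renz, \emph{Valuations on free resolutions and higher geometric invariants of groups}, Comment. Math. Helv. 63 (1988).

\bibitem[Bo86]{Bo86} F.~Bonahon, \emph{Bouts des vari\'et\'es hyperboliques de dimension 3}, Ann. of Math. 124 (1986).

\bibitem[BD15]{BD15} J.~Brock, N.~Dunfield, \emph{Injectivity radii of hyperbolic integer homology 3-spheres}, Geom. Topol. 19 (2015).

\bibitem[CT07]{CT07} J.~Cannon, W.~Thurston, \emph{Group invariant Peano curves}, Geom. Topol. 11 (2007).

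\bibitem[GS17]{GS17} {\L}.~Grabowski, T.~Schick, \emph{On computing homology gradients over finite fields}, Math. Proc. Cambridge Philos. Soc. 162 (2017), arXiv:1410.1693.

\bibitem[Gu26]{Gu26} Q.~Guo, \emph{Cofinal towers with vanishing homology torsion}, arXiv:2608.06601.

\bibitem[HW08]{HW08} F.~Haglund, D.~Wise, \emph{Special cube complexes}, Geom. Funct. Anal. 17 (2008).

\bibitem[He23]{He23} G.~Herrmann, \emph{Sutured manifolds and $\ell^2$-Betti numbers}, Q. J. Math. 74 (2023).

\bibitem[Ka26]{Ka26} H.~Kammeyer, \emph{A counterexample to the determinant approximation conjecture}, arXiv:2609.15567.

\bibitem[Ki20]{Ki20} D.~Kielak, \emph{Residually finite rationally solvable groups and virtual fibring}, J. Amer. Math. Soc. 33 (2020).

\bibitem[L\^e14]{Le14} T.~L\^e, \emph{Homology torsion growth and Mahler measure}, Comment. Math. Helv. 89 (2014); numbering as in arXiv:1010.4199.

\bibitem[L\^e18]{Le18} T.~L\^e, \emph{Growth of homology torsion in finite coverings and hyperbolic volume}, Ann. Inst. Fourier 68 (2018), arXiv:1412.7758.

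\bibitem[L\"u02]{Lu02} W.~L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

\bibitem[L\"u13]{Lu13} W.~L\"uck, \emph{Approximating $L^2$-invariants and homology growth}, Geom. Funct. Anal. 23 (2013).

\bibitem[L\"u16]{Lu16} W.~L\"uck, \emph{Survey on approximating $L^2$-invariants by their classical counterparts}, arXiv:1501.07446.

\bibitem[LS99]{LS99} W.~L\"uck, T.~Schick, \emph{$L^2$-torsion of hyperbolic manifolds of finite volume}, Geom. Funct. Anal. 9 (1999).

\bibitem[Mi06]{Mi06} A.~Minasyan, \emph{Separable subsets of GFERF negatively curved groups}, J. Algebra 304 (2006).

\bibitem[St62]{St62} J.~Stallings, \emph{On fibering certain 3-manifolds}, in: Topology of 3-manifolds and related topics, Prentice-Hall, 1962.

\bibitem[Th79]{Th79} W.~Thurston, \emph{The geometry and topology of three-manifolds}, Princeton lecture notes, 1979.

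\bibitem[Th86]{Th86} W.~Thurston, \emph{A norm for the homology of 3-manifolds}, Mem. Amer. Math. Soc. 59 (1986).

\bibitem[Wi04]{Wi04} D.~Wise, \emph{Cubulating small cancellation groups}, Geom. Funct. Anal. 14 (2004).

\bibitem[Wi21]{Wi21} D.~Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Studies 209, Princeton University Press, 2021.

\end{thebibliography}

\end{document}
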